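\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\ic}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\jp}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Maximal tori with polynomial decay for NLS]{Maximal invariant tori with polynomial decay for completely resonant nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

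\begin{abstract}
We consider nonlinear Schr\"odinger equations on the circle with an analytic nonlinearity containing a cubic term, and with no external parameter. We prove that, for $s$ large and $\varepsilon$ small, most of the linear tori with amplitudes of order $\varepsilon\jp{k}^{-s}$ persist. The resulting tori are maximal in the sense of Bourgain, and they are analytic Lagrangian submanifolds. In this regime, this answers positively a question of Kuksin. We also prove that small Gaussian initial data of high but finite Sobolev regularity generate almost periodic solutions with probability close to one. The main tool is a KAM scheme in which the actions are revealed scale by scale and the perturbation is measured in an $\ell^p$ quasi-norm with $p<1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the small solutions of
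\begin{equation}\label{NLS}\tag{NLS}
\ic\partial_tu+\partial_x^2u=f(|u|^2)u,\qquad x\in\mathbb{T}=\R/2\pi\Z .
\end{equation}
Throughout, $f$ is real analytic near the origin, $f(0)=0$ and $f'(0)\neq0$. We write $u=\sum_k u_ke^{\ic kx}$. The linear flow preserves every action $|u_k|^2$, and hence the straight tori
$$
\bT_\xi=\{u \ | \ \forall k\in\Z,\ |u_k|^2=\xi_k\},\qquad \xi\in\R_+^\Z .
$$
We ask which of these tori survive the nonlinearity, and whether they carry most of the small solutions. The linear frequencies $k^2$ are integers, so non-resonance can only come from the choice of $\xi$.

\medskip

Kuksin--P\"oschel \cite{KP96} treated finitely supported $\xi$. Bernier--Gr\'ebert--Robert \cite{BGR24} reached infinite lacunary supports, by adding the modes successively as in \cite{Pos02}; see \cite{WY26,Hua26} for related results on other equations. Bernier--Procesi \cite{BP26} then allowed an arbitrary support, and so obtained the first full dimensional tori of \eqref{NLS}. Their actions decay at an unspecified, at least superexponential, rate. As they point out, their construction does not give Bourgain's estimate
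\begin{equation}\label{maximal}
\forall u\in\mathcal{T},\ \forall k\in\Z,\qquad 0<\sqrt{\xi_k}/2\le|u_k|\le2\sqrt{\xi_k},
\end{equation}
which defines the \emph{maximal} tori $\mathcal{T}$. For typical small data, the actions are known to be almost preserved over long but finite times \cite{Bou00,BFG20}.

\medskip

More is known when a random convolution potential is added to the equation. Bourgain \cite{Bou05} built maximal tori with $\xi_k\sim e^{-c\sqrt{|k|}}$ (see also \cite{BMP21}), and Cong \cite{Con24} reached $e^{-c\log^{a}|k|}$ with $a>2$. Biasco--Corsi--Gentile--Procesi \cite{BCGP24} showed that most small Gevrey data give almost periodic solutions. All these solutions are $C^\infty$. The persistence of full dimensional tori whose actions decay like a power of $|k|$ is a problem of Kuksin \cite[Problem 7.1]{Kuk04}. Even with a potential, we know of no positive answer. The tori of finite regularity in \cite{BMP23} have sparse supports, and Tong--Li \cite{TL26} have constructed a Diophantine potential for which persistence fails.

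\medskip

We work with no potential and prove that, in high but finite regularity,
\begin{center}
\emph{most small tori with polynomially decaying actions persist as maximal tori,\\ and most small initial data generate almost periodic solutions.}
\end{center}

\subsection*{Notations} We set $\jp{k}=\sqrt{1+k^2}$ and $\Sigma(y)=\sum_ky_k$, and $(e_k)$ is the canonical basis. We use the multi-index notations $m!=\prod m_k!$, $|m|=\sum|m_k|$ and $I^m=\prod I_k^{m_k}$. The letter $C$ denotes constants which depend only on $f$ and on the regularity exponents.

\section{Main results}

\subsection{The phase space} For $s\ge2$ we use the convolution algebra
$$
X_s=\{u\in\C^\Z \ | \ \|u\|_s:=\sup_k\jp{k}^s|u_k|<\infty\}.
$$
On a bounded subset of $X_s$, the product topology coincides with that of $X_{s'}$, $s'<s$, and with that of $H^r$, $r<s-\frac12$. Continuity and compactness refer to this topology unless stated otherwise. We set
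$$
s_0=10^{10}\qquad\text{and}\qquad c_0=10^{-4}.
$$

\subsection{The results}

\begin{theorem}\label{thm:main}
Let $s\ge s_0$. There exists $\varepsilon_0=\varepsilon_0(f,s)>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, let $(a_k)$ be any sequence such that
\begin{equation}\label{profile}
\forall k\in\Z,\qquad 0\le a_k\le\varepsilon^2\jp{k}^{-2s},
\end{equation}
and draw the $\xi_k$ independently and uniformly in $[a_k/2,a_k]$. With probability at least $1-\varepsilon^{c_0}$, there exist $\omega\in\R^\Z$ and a homeomorphism $\Psi:\bT_\xi\to\mathcal{T}\subset X_s$ such that
\begin{itemize}
\item for all $v\in\bT_\xi$, $t\mapsto\Psi\big((e^{-\ic\omega_kt}v_k)_k\big)$ is a global solution of \eqref{NLS},
\item for all $v\in\bT_\xi$ and $k\in\Z$,
\begin{equation}\label{close}
|\Psi(v)_k-v_k|\le\varepsilon^{5/4}\jp{k}^{-s},
\end{equation}
\item the frequencies $(\omega_k)_{k\in\operatorname{supp}\xi}$ are rationally independent, and for all $k$
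$$
\big|\omega_k-k^2-f'(0)(2\Sigma(\xi)-\xi_k)\big|\le\varepsilon^{5/2}.
$$
\end{itemize}
\end{theorem}

These solutions are almost periodic and dense in $\mathcal{T}$. If $\operatorname{supp}\xi$ is infinite, they are not quasi-periodic (see the appendix of \cite{BGR24}).

\begin{corollary}\label{cor:max}
If $a_k=\varepsilon^2\jp{k}^{-2s}$ for all $k$, these tori satisfy \eqref{maximal}. Moreover, they are real analytic submanifolds of the Banach space $X_s$, and they are Lagrangian: each tangent space is equal to its symplectic orthogonal.
\end{corollary}

\begin{theorem}\label{thm:gauss}
Let $\varsigma\ge s_0+1$, let $0<\eta\le\frac14$, and let $g_k$ be independent standard complex Gaussian variables. If $\kappa>0$ is small enough then, with probability at least $1-\kappa^{c_0}$, the solution of \eqref{NLS} with initial datum
$$
u(0,x)=\kappa\sum_{k\in\Z}g_k\jp{k}^{-\varsigma}e^{\ic kx}
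$$
is global, and almost periodic in $H^r$ for all $r<\varsigma-\frac12-\eta$. Its orbit is dense in an invariant torus homeomorphic to $\mathbb{T}^\Z$, and
$$
\forall t\in\R,\ \forall k\in\Z,\qquad\big||u_k(t)|-|u_k(0)|\big|\le\kappa^{6/5}\jp{k}^{-\varsigma+\eta}.
$$
\end{theorem}

\subsection{Comments about the results}
\begin{itemize}
\item As in \cite{BP26}, the support of $\xi$ is arbitrary. Here the size of each action is also prescribed, and $\varepsilon_0$ depends neither on the support nor on $(a_k)$.
\item The points of the tori of Corollary \ref{cor:max} belong to $H^r$ exactly when $r<s-\frac12$. There is no conflict with \cite{TL26}, where the potential is tuned to create a sequence of near resonances.
\item In \cite{BP26} the Lagrangian property concerns tangent cones in $H^r$, and follows from the fact that $\Psi$ is a \emph{symplectic deformation}. We do not claim that our $\Psi$ is one. Estimate \eqref{close} lets us use the usual notion of submanifold instead, as in \cite{BCGP24}.
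\item Two questions are left open. The exponent $s_0$ is certainly far from optimal, and we do not determine the optimal one. Also, if $a_k$ is much smaller than the bound \eqref{profile}, then \eqref{close} does not imply \eqref{maximal}.
\end{itemize}

\section{Formalism and discussions about the proof}

\subsection{Hamiltonian formalism}
We treat $u$ and $\bar u$ as independent variables in $X_s^\C=X_s\times X_s$. A point of $X_s^\C$ is still denoted by $u$, and $|u_k|$ then stands for the larger of the two moduli. It is \emph{real} if $\bar u$ is the conjugate of $u$. We set $I_k=u_k\bar u_k$ and
$$
\varpi(x,y)=\ic\sum_k(x_k\bar y_k-\bar x_ky_k),\qquad V_B=(-\ic\partial_{\bar u}B,\ic\partial_uB),\qquad\{A,B\}=\dd A(V_B).
$$
Thus $\dd B=\varpi(V_B,\cdot)$. We write $\ad_BA=\{A,B\}$, and $\Phi_B^t$ is the flow of $V_B$. When $V_B$ is a holomorphic vector field on an open subset of $X_s^\C$, the map $\Phi_B^t$ is holomorphic and injective, and its differential is symplectic and invertible. Equation \eqref{NLS} reads $\dot u=V_H(u)$, where
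$$
H=Z_2+\int_{\mathbb T}F(|u|^2)\frac{\dd x}{2\pi},\qquad Z_2=\sum_kk^2I_k,\qquad F'=f,\quad F(0)=0.
$$
We also set $\beta=f'(0)$ and $Z_4=\beta\big(\Sigma(I)^2-\frac12\sum_kI_k^2\big)$.

For a finitely supported $\ell\in\Z^\Z$, with positive and negative parts $\ell^\pm$, we set
$$
u^\ell=\prod_ku_k^{\ell_k^+}\bar u_k^{\ell_k^-},\qquad E(\ell)=\sum_kk^2\ell_k,\qquad\nu(\ell)=|\ell|+|E(\ell)|^{1/5}.
$$
The function $\nu$ is subadditive, and $\{I_k,u^\ell\}=\ic\ell_ku^\ell$. The \emph{indices} of $\ell$ are the integers $k$, each repeated $|\ell_k|$ times. The set of \emph{harmonics} is
$$
\cL=\Big\{\ell \ \Big| \ \sum_k\ell_k=\sum_kk\ell_k=0\Big\}.
$$

\subsection{Global constants}\label{sub:const}
We fix $s\ge s_0$, a sequence satisfying \eqref{profile}, and
$$
p=1/300,\qquad\tau=400,\qquad\sigma=2\cdot10^5 .
$$
The scales are
\begin{gather*}
\delta_0=4\varepsilon^2,\qquad\theta_n=\delta_n^{0.01},\qquad\delta_{n+1}=\theta_n\delta_n,\\
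\rho_n=\delta_n^{1.31},\qquad\gamma_n=\theta_n^{0.95}\delta_n,\qquad M_n=\delta_n^{-10^{-6}},\\
r_{n,k}=\delta_n\jp{k}^{-2\sigma}+\delta_n^{1.3}\jp{k}^{-2\tau}.
\end{gather*}
For given $C,c>0$ and $\varepsilon$ small, we have $C^{n+1}\delta_n^c\le1$ and $\sum_{j\ge n}\delta_j^c\le2\delta_n^c$ for all $n$. We use this without comment, for finitely many pairs $(C,c)$. When $n$ is fixed we omit it, and a prime refers to $n+1$.

In view of Theorem \ref{thm:gauss}, we allow slightly more general laws. The $\xi_k$ are independent, and $\xi_k$ lies in an interval $J_k^0$ equal to $[a_k/2,a_k]$ or to $[0,a_k]$. If $a_k>0$, its density on $J_k^0$ is proportional to $e^{-\lambda_kx/a_k}$, where
\begin{equation}\label{lambda}
0\le\lambda_k\le\jp{k}\log^2\varepsilon .
\end{equation}

\subsection{Discussions about the proof}

\subsubsection{General strategy} As in Arnold's scheme \cite{Arn63}, the frequencies are functions of the actions, on shrinking domains. As in \cite{Bou05}, we use no angle variables. At step $n$ the Hamiltonian is $Z_2+h(I)+\sum_{\ell\ne0}P_\ell(I)u^\ell$. It depends on $\xi$ only through a cell of size about $\delta_n$ containing $\xi$.

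\subsubsection{Small divisors} Under a Diophantine condition, each step would cost a fixed number of derivatives. This is the usual obstruction to polynomial decay. We impose no such condition: the harmonics with a small divisor are simply kept. Given the cell of step $n$, the next cell is still random, and a given divisor is small only with probability $\theta_n^{0.02}$. By Markov's inequality, the harmonics kept for this reason usually carry a fraction at most $\theta_n^{0.01}$ of $\sum|P_\ell|^p$. For the quasi-norm this is a gain of $\theta_n^{0.01/p}=\theta_n^3$, and it costs no regularity. Since $\ell^p$ is a convolution algebra, Poisson brackets can be estimated as usual. Fractional moments are classical in localization theory \cite{AM93}, and they are used in \cite{TL26} for one normal form step.

\subsubsection{Small actions and the twist} Actions much smaller than $\delta_n$ cannot modulate the frequencies. A harmonic with six indices of this kind is small by homogeneity. For the other harmonics we follow an idea of \cite{BP26}: the twist is measured in $\ell^2$ modulo the mass, and tested in the direction of $\ell$. We prove the corresponding bound once, after a first normal form in the spirit of the regularization of \cite{BGR24}. It is then part of an algebra norm, so no T\"oplitz structure has to be propagated.

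\section{A first normal form}

\subsection{A class of symbols}
For $q\ge2$, consider the polynomials
$$
P=\sum_{k_1+\dots+k_q=k_{q+1}+\dots+k_{2q}}P(\bk)\,u_{k_1}\cdots u_{k_q}\bar u_{k_{q+1}}\cdots\bar u_{k_{2q}},
$$
whose \emph{symbol} $P(\bk)$ is symmetric in the first $q$ and in the last $q$ variables. We set $E(\bk)=\sum_{i\le q}k_i^2-\sum_{i>q}k_i^2$ and, for $x\in\Z$,
$$
\Lambda_q=(q-1)^5,\qquad\pi_q(x)=\mathbf 1_{|x|<\Lambda_q},\qquad\psi_q(x)=\mathbf 1_{|x|\ge\Lambda_q}\Lambda_q/x .
$$

\begin{definition}
An \emph{elementary function of order $q$} on $\Z^N$ is a finite, possibly empty, product $\prod_e\phi_e(E_e)$, where $\phi_e\in\{\pi_j,\psi_j \,|\, 2\le j\le q\}$ and $E_e$ is a polynomial of degree at most two with integer coefficients. We denote by $[P]$ the infimum of $\sum|c_i|$ over the ways of writing the symbol of $P$ as a finite sum $\sum c_iA_i$, with $A_i$ elementary of order $q$.
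\end{definition}

Clearly $|P(\bk)|\le[P]$. If $P$ and $\tilde P$ have degrees $2q$ and $2\tilde q$, then
\begin{equation}\label{symb}
[\{P,\tilde P\}]\le2q\tilde q\,[P][\tilde P].
\end{equation}
Indeed, the bracket is a sum of $2q\tilde q$ contractions. In each of them, the contracted index is an integer linear form in the other ones. Symmetrization is an average over permutations, so it does not increase $\sum|c_i|$.

\subsection{Removing the large divisors}

\begin{proposition}\label{prop:nf}
There exist real polynomials $S_q,R_q$ of degree $2q$, $q\ge2$, such that $R_2=Z_4$,
$$
|S_q(\bk)|\le C^q\jp{E(\bk)}^{-1},\qquad[R_q]\le C^q,\qquad R_q(\bk)=0\ \text{ if }\ |E(\bk)|\ge\Lambda_q,
$$
and such that the following holds for each $s'\ge2$. On a ball of $X_{s'}^\C$ centered at $0$, the maps $\Phi^1_{S_2}\circ\dots\circ\Phi^1_{S_q}$ converge uniformly to an injective holomorphic symplectic map $\Psi_0$ with invertible differential, and
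$$
\|\Psi_0(u)-u\|_{s'}\le C\|u\|_{s'}^3,\qquad H\circ\Psi_0=Z_2+\sum_{q\ge2}R_q .
$$
\end{proposition}

\begin{proof}
We first work with formal series $P=\sum_{m\ge2}P_m$, where $P_m$ has degree $2m$, and we set $[P]_z=\sum[P_m]z^m$. We start from $P^{(2)}=H-Z_2$, whose symbols are constant, so that $[P^{(2)}]_z=O(z^2)$. Given $P^{(q)}$, we define $S_q$, $R_q$ and $P^\sharp$ by multiplying the symbol of $P^{(q)}_q$ by $\ic\Lambda_q^{-1}\psi_q(E)$, by $\pi_q(E)$ and by $1-\pi_q(E)$ respectively. Then $\{Z_2,S_q\}=-P^\sharp$, and $\exp(\ad_{S_q})(Z_2+P^{(q)})=Z_2+P^{(q+1)}$ with
$$
P^{(q+1)}=(P^{(q)}-P^\sharp)+\sum_{j\ge1}\frac1{j!}\ad_{S_q}^j\Big(P^{(q)}-\frac{P^\sharp}{j+1}\Big).
$$
Here $[P^{(q)}-P^\sharp]_z\le[P^{(q)}]_z$ and $[P^\sharp]_z\le2[P^{(q)}]_z$. The last sum only contains degrees larger than $2q$.

By \eqref{symb}, $[\ad_{S_q}P]_{ze^{-\lambda}}\le2q[S_q]z^{q-1}(e\lambda)^{-1}[P]_z$ for $\lambda>0$. Set $z_{q+1}=z_qe^{-1/q^2}$ and $x_q=[P^{(q)}]_{z_q}/z_q$. Applying the last bound $j$ times with $\lambda=1/(jq^2)$ gives
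$$
\frac1{j!}[\ad_{S_q}^jP]_{z_{q+1}}\le(2q^3\Lambda_q^{-1}x_q)^j[P]_{z_q}\le(64q^{-2}x_q)^j[P]_{z_q}.
$$
Hence $x_q\le2^{-8}$ implies $x_{q+1}\le e^{2/q^2}x_q$. We choose $z_2$ so that $x_2\le2^{-10}$. Then $x_q\le2^{-8}$ and $z_q\ge z_2/2$ for all $q$. So $[P_q^{(q)}]\le C^q$, which gives the bounds on the symbols. For $q=2$, the condition $E(\bk)=0$ forces $\{k_1,k_2\}=\{k_3,k_4\}$, whence $R_2=Z_4$.

Since $X_{s'}$ is an algebra, $\|V_{S_q}(u)\|_{s'}\le C^q\|u\|_{s'}^{2q-1}$. On a small ball these vector fields are summable, and by Cauchy's estimate so are their differentials. The convergence and the properties of $\Psi_0$ follow. Finally, $H\circ\Psi_0$ and $Z_2+\sum R_q$ are holomorphic and have the same Taylor series.
\end{proof}

\subsection{Bilinear estimates}
The twist will be measured with the norm
$$
\|y\|_*=\|y\|_{\ell^2}+|\Sigma(y)|\le2\|y\|_{\ell^1}.
$$

\begin{lemma}\label{lem:matrix}
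Let $y,z\in\ell^1$, and let $A$ be elementary of order $q$ on $\Z$, respectively on $\Z^2$. Then
$$
\Big|\sum_jA(j)y_j\Big|\le C\Lambda_q\|y\|_*,\quad\text{respectively}\quad\Big|\sum_{j,k}A(j,k)y_jz_k\Big|\le C\Lambda_q^2\|y\|_*\|z\|_* .
$$
\end{lemma}

\begin{proof}
Each factor satisfies $|\phi_e(x)|\le\min(1,2\Lambda_q/\jp{x})$. Moreover, $\phi_e$ is the sequence of Fourier coefficients of a function bounded by $C\Lambda_q$, because the partial sums of $\sum\sin(nt)/n$ are uniformly bounded. So the matrix $(\phi_e(x+x'))_{x,x'}$ has norm at most $C\Lambda_q$ on $\ell^2$.

A nonconstant polynomial of degree at most two takes each value at most twice. In one variable, $A$ is therefore constant or satisfies $\|A\|_{\ell^2}\le C\Lambda_q$. This proves the first bound. We turn to the second one.

\smallskip
\noindent\emph{$\bullet$ Case 1: some $E_e$ contains the monomial $jk$.} Consider the rows ($j$ fixed) of the matrix $\jp{E_e(j,k)}^{-1}$. If $E_e$ contains $k^2$, then $|E_e|\ge|k-x_j||k-x_j'|$ for some real $x_j,x'_j$, so the row sums are at most $C$. Otherwise $E_e$ is affine in $k$, with integer slopes $B_j$ which are pairwise distinct. We delete the row with $B_j=0$, if there is one. In any other row, apart from one entry closest to the root, the squares of the entries add up to at most $CB_j^{-2}$.

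Thus, after deleting at most one row, the row sums are bounded outside a set of entries of bounded Hilbert--Schmidt norm. The same holds for the columns. By Schur's test, $A$ has norm at most $C\Lambda_q$ on $\ell^2$ once at most one row and one column are deleted. These are handled by the first bound.

\smallskip
\noindent\emph{$\bullet$ Case 2: each $E_e$ has the form $p_e(j)+\tilde p_e(k)$.} Call $e$ mixed if neither $p_e$ nor $\tilde p_e$ is constant. With no mixed factor, $A$ is a tensor product and we use the first bound twice. With exactly one, $A=A_1(j)A_2(k)\phi_e(p_e(j)+\tilde p_e(k))$ with $|A_i|\le1$. Its norm on $\ell^2$ is then at most twice that of $(\phi_e(x+x'))$. With two mixed factors $e,e'$, we have $|A|\le\phi_e(E_e)^2+\phi_{e'}(E_{e'})^2$, whose row and column sums are at most $C\Lambda_q^2$.
\end{proof}

\section{Analytic Hamiltonians on cells}

\subsection{Cells}
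At generation $n$, we halve $J_k^0$ repeatedly until the pieces have length at most $r_{n,k}/4$. The site $k$ is \emph{cut} if at least one halving is needed. A \emph{cell} is a product $Q=\prod_kJ_k$ of such pieces, and its \emph{corner} is $\zeta=(\inf J_k)_k$. The \emph{children} of $Q$ are the cells $Q'\subset Q$ of generation $n+1$. By \eqref{profile}, there is a single cell $Q_0$ of generation $0$.

\begin{definition}
At generation $n$, the site $k$ is \emph{active} if $a_k\ge\theta_n^{0.9}r_{n,k}$. It is \emph{low} if $r_{n,k}\ge\rho_n$.
\end{definition}

\begin{lemma}\label{lem:active}
Cut sites are active. If $k$ is active, then $\jp{k}^{2\sigma}\le\theta^{-0.01}$, and the conditional density of $\xi_k$ on $J_k$ is monotone and at most $\delta^{-1}\theta^{-0.92}$. The sites $|k|\le M_n^6$ are low at generation $n+1$.
\end{lemma}

\begin{proof}
A cut site has $a_k>r_k/4$. An active site has $\jp{k}^{2(s-\sigma)}\le\delta^{-2}$, and $2\sigma/(s-\sigma)\le10^{-4}$. This gives the bound on $\jp k$, and then $|J_k|\ge\min(a_k/2,r_k/8)\ge\frac12\delta\theta^{0.91}$. The conditional density is at most $(1+\lambda_k)/|J_k|$, and $2(1+\lambda_k)\le\theta^{-0.01}$ by \eqref{lambda}. Finally, if $|k|\le M^6$ then $\jp{k}^{2\tau}\le C\delta^{-0.0048}\le(\delta')^{-0.01}$.
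\end{proof}

In particular, each generation has finitely many cells. For $0<\alpha\le3$ we set
$$
D_\alpha(Q)=\Big\{\zeta+y+z\in\C^\Z \ \Big| \ \forall k,\ |y_k|\le\alpha r_k,\quad\sum_k|z_k|^{1/2}<(\alpha\rho)^{1/2}\Big\}.
$$
This set is star-shaped with respect to $\zeta$. It is open in the space $\ell^{1/2}$, with the metric $\sum|I_k-\tilde I_k|^{1/2}$. We have
\begin{equation}\label{nest}
Q\subset D_{1/4}(Q),\qquad D_3(Q')\subset D_{1/2}(Q),\qquad\sup_{I\in D_3(Q)}\|I-\zeta\|_*\le C\delta .
\end{equation}
Moreover, if $\tilde\alpha<\alpha$ and $I\in D_{\tilde\alpha}(Q)$, then $I+xe_k\in D_\alpha(Q)$ as soon as
\begin{equation}\label{discs}
|x|\le(\alpha-\tilde\alpha)r_k\qquad\text{or}\qquad|x|\le(\sqrt\alpha-\sqrt{\tilde\alpha})^2\rho .
\end{equation}

\subsection{Definition of the class}
A function $G$ on $D_\alpha(Q)$ is called holomorphic if it is continuous, and holomorphic on finite dimensional affine subspaces. We denote by $\|\dd G\|$ and $\|\dd^2G\|$ the norms of its differentials as forms for $\|\cdot\|_*$. By Leibniz' rule,
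$$
|G|_{Q,\alpha}=\sup_{D_\alpha(Q)}\Big(|G|+\rho\|\dd G\|+\frac{\rho^2}2\|\dd^2G\|\Big)
$$
is a Banach algebra norm. We set $b_k=(\zeta_k+7r_k)^{1/2}$, so that
\begin{equation}\label{Ik}
|I_k|_{Q,\alpha}\le b_k^2\quad\text{and}\quad b_k^2\ge\rho\qquad\text{if $k$ is low.}
\end{equation}

\begin{definition}
Let $Q$ be a cell of generation $n$. For $P=\sum_{\ell\in\cL}P_\ell(I)u^\ell$ we set
$$
\|P\|_{Q,\alpha}=\Big(\sum_{\ell\in\cL}\big(|P_\ell|_{Q,\alpha}\,w_{Q,\alpha}(\ell)\big)^p\Big)^{1/p},\qquad w_{Q,\alpha}(\ell)=e^{(1+4^{-n}\alpha)\nu(\ell)}\,b^\ell,
$$
where $b^\ell=\prod_kb_k^{|\ell_k|}$. We call $P$ real if $P_{-\ell}(I)=\overline{P_\ell(\bar I)}$ for all $\ell$.
\end{definition}

The $p$-th power of this quasi-norm is subadditive. Since $\|\cdot\|_{\ell^1}\le\|\cdot\|_{\ell^p}$, a series with $\|P\|_{Q,\alpha}<\infty$ converges normally on the open set
$$
\cU_\alpha(Q)=\Big\{u\in X_\tau^\C \ \Big| \ I(u)\in D_\alpha(Q),\quad\sup_k|u_k|/b_k<e^{1+4^{-n}\alpha}\Big\}.
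$$
If $Q'$ is a child of $Q$, then $b_k'\le b_k$. By \eqref{nest}, it follows that the closure of $\cU_2(Q')$ in $X_\tau^\C$ lies in $\cU_1(Q)$, and that
\begin{equation}\label{mono}
|G|_{Q',3}\le|G|_{Q,1},\qquad\frac{w_{Q',3}(\ell)}{w_{Q,1}(\ell)}=e^{-4^{-n-1}\nu(\ell)}\prod_k\Big(\frac{b_k'}{b_k}\Big)^{|\ell_k|}\le1 .
\end{equation}

\subsection{Poisson brackets and flows}
A \emph{generator} on a cell is a real series $\chi$ with finitely many harmonics, all of whose indices are low.

\begin{lemma}\label{lem:bracket}
Let $\chi$ be a generator on a cell $Q$ of generation $n$. For $1\le\tilde\alpha<\alpha\le2$,
$$
\|\{P,\chi\}\|_{Q,\tilde\alpha}\le\frac{C\,16^n}{(\alpha-\tilde\alpha)\rho}\,\|P\|_{Q,\alpha}\|\chi\|_{Q,3}.
$$
\end{lemma}

\begin{proof}
Let $\ell$ be a harmonic of $P$ and $\lambda$ a harmonic of $\chi$. We have $u^\ell u^\lambda=I^mu^{\ell+\lambda}$, where $2m_k=|\ell_k|+|\lambda_k|-|\ell_k+\lambda_k|$. Thus $m$ is supported on low sites. The bracket $\{P_\ell u^\ell,\chi_\lambda u^\lambda\}$ equals $\ic Gu^{\ell+\lambda}$, where
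$$
G=\big(\chi_\lambda\,\dd P_\ell(\lambda)-P_\ell\,\dd\chi_\lambda(\ell)\big)I^m+P_\ell\chi_\lambda\sum_{k\,:\,m_k\ge1}(\ell_k^-\lambda_k^+-\ell_k^+\lambda_k^-)I^{m-e_k}.
$$
We apply Cauchy's estimate, to the functions and to their first two differentials, on the discs \eqref{discs}. We use the first disc for $P_\ell$ and the second one for $\chi_\lambda$. With \eqref{Ik}, this gives
$$
|G|_{Q,\tilde\alpha}\,b^{\ell+\lambda}\le\frac C\rho\Big(\frac{|\lambda|}{\alpha-\tilde\alpha}+|\ell|+|\ell||\lambda|\Big)|P_\ell|_{Q,\alpha}\,b^\ell\,|\chi_\lambda|_{Q,3}\,b^\lambda .
$$
The exponential weights absorb $|\ell|$ at the cost $4^n/(\alpha-\tilde\alpha)$, and $|\lambda|$ at the cost $4^n$. We conclude with the subadditivity of $\nu$ and the inequality $\|x*y\|_{\ell^p}\le\|x\|_{\ell^p}\|y\|_{\ell^p}$.
\end{proof}

To estimate vector fields, we use the formula
\begin{equation}\label{field}
\partial_{\bar u_k}P=\sum_\ell\big(u_k\,\partial_kP_\ell\,u^\ell+P_\ell\,\partial_{\bar u_k}u^\ell\big),\qquad|\partial_kP_\ell|\le2\rho^{-1}|P_\ell|_{Q,\alpha},
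\end{equation}
and its analogue for $\partial_{u_k}$. If $k$ is an index of $\ell\in\cL$, one of the remaining indices $j$ satisfies $\jp{k}\le|\ell|\jp{j}$, because $\sum_i i\ell_i=0$. If $\sup_i|u_i|/b_i\le B$ with $B\ge1$, then for this $j$
\begin{equation}\label{second}
|\partial_{\bar u_k}u^\ell|\le|\ell|B^{|\ell|}b^\ell\frac{|u_j|}{b_jb_k}.
\end{equation}

\begin{lemma}\label{lem:flow}
Let $\chi$ be a generator on a cell $Q'$ of generation $n+1$, with $\|\chi\|_{Q',3}\le\delta^{1.49}$, where $\delta=\delta_n$. For complex $|t|\le\delta^{-0.15}$, the flow $\Phi_\chi^t$ maps $\cU_1(Q')$ into $\cU_2(Q')$. We have $\|V_\chi(u)\|_s\le\delta^{0.165}\|u\|_s$ on $\cU_2(Q')$ and, for $u\in\cU_1(Q')$,
\begin{equation}\label{flowest}
\|\Phi_\chi^t(u)-u\|_s\le|t|\delta^{0.16}\|u\|_s,\qquad|I_k(\Phi^1_\chi(u))-I_k(u)|\le\delta_{n+1}^{1.4}.
\end{equation}
If $\|P\|_{Q',2}<\infty$, then $P\circ\Phi^1_\chi=\sum_j\ad_\chi^jP/j!$ on $\cU_1(Q')$, and
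\begin{equation}\label{lie}
\|\ad_\chi^jP/j!\|_{Q',1}\le\delta^{0.165j}\|P\|_{Q',2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\rho'=\delta^{1.3231}$, we have $\|\chi\|_{Q',3}/\rho'\le\delta^{0.1669}$. We apply \eqref{field} and \eqref{second} on $\cU_2(Q')$. In \eqref{second}, the sites $j$ and $k$ are low, so $b_j',b_k'\ge\sqrt{\rho'}$. We bound $|u_j|$ either by $Cb_j'$ or by $|\ell|^s\jp{k}^{-s}\|u\|_s$. The exponential weights absorb $|\ell|^{s+1}$ at the cost $C^{n+1}$. We get
$$
|V_\chi(u)_k|\le\delta^{0.165}b_k',\qquad\|V_\chi(u)\|_s\le\delta^{0.165}\|u\|_s .
$$
In particular $V_\chi$ is bounded in $X_\tau^\C$, hence holomorphic. Moreover, $\{I_k,\chi\}=\ic\sum\ell_k\chi_\ell u^\ell$ vanishes unless $k$ is low, and it is bounded by $4^{n+1}\delta^{1.49}$.

So, for $|t|\le\delta^{-0.15}$, the action $I_k$ moves by less than $r_k'/2$, and $u_k$ moves by less than $4^{-n-2}b_k'$. A trajectory starting in $\cU_1(Q')$ thus stays in $\cU_{3/2}(Q')$, and it extends to the whole disc. It is bounded in $X_s$ if it starts there, since $|\dot u_k|\le|u_k|$ for all but finitely many $k$. Gr\"onwall's lemma and the bound on $\{I_k,\chi\}$ then give \eqref{flowest}.

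Estimate \eqref{lie} follows from $j$ applications of Lemma \ref{lem:bracket} with $\alpha-\tilde\alpha=1/j$. The Lie series is the Taylor series of the holomorphic function $t\mapsto P(\Phi_\chi^t(u))$, evaluated at $t=1$.
\end{proof}

\subsection{Application to \eqref{NLS}}

\begin{definition}
A pair $(h,P)$ is \emph{adapted} to a cell $Q$ of generation $n$ if $h$ is a real bounded holomorphic function on $D_1(Q)$, $P$ is a real series without the harmonic $\ell=0$, and
$$
\|P\|_{Q,1}\le\delta_n^{5/2},\qquad\sup_{D_1(Q)}\|\dd^i(h-Z_4)\|\le\sum_{j=0}^n\delta_j^{0.01}\quad\text{for } i=1,2 .
$$
\end{definition}

\begin{proposition}\label{prop:init}
There is a pair $(h^{(0)},P^{(0)})$ adapted to $Q_0$ such that $H\circ\Psi_0=Z_2+h^{(0)}+P^{(0)}$ on $\cU_1(Q_0)$. Moreover, $\|\dd(h^{(0)}-Z_4)\|\le C\delta_0^2$ on $D_1(Q_0)$.
\end{proposition}

\begin{proof}
Write $R_q=\sum_\ell R_{q,\ell}(I)u^\ell$ and $\hat\ell=\ell^++\ell^-$. Let $R_q(\ell,m)$ be the value of the symbol on the monomial $I^mu^\ell$. Counting permutations, we find
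$$
R_{q,\ell}=q!^2\sum_{|m|=q-|\ell|/2}\frac{I^m}{m!}\frac{R_q(\ell,m)}{(m+\hat\ell)!}.
$$
Hence, with $c=m+\hat\ell$,
$$
\partial_j\partial_kR_{q,\ell}=q!^2\sum_{|m|=q-|\ell|/2-2}\frac{I^m}{m!\,c!}\cdot\frac{R_q(\ell,m+e_j+e_k)}{(c_j+1)(c_k+1+\mathbf 1_{j=k})}.
$$
For fixed $\ell$ and $m$, the last numerator is a combination of elementary functions of $(j,k)$, so Lemma \ref{lem:matrix} applies. The term $\mathbf 1_{j=k}$ only adds a bounded diagonal matrix. The map $y\mapsto(y_j/(c_j+1))_j$ has norm at most $Cq$ for $\|\cdot\|_*$, since $c$ has at most $2q$ nonzero entries. So the last fraction defines a bilinear form of norm at most $C^q$. The first differential is treated in the same way.

On $D_1(Q_0)$ we have $\sum|I_k|^{1/2}\le C\sqrt{\delta_0}$, so $\sum_{|m|=N}|I^m|/m!^2\le(C\delta_0)^N/N!^2$. We also have $c!\ge m!\,\hat\ell!$. For $i\in\{0,1,2\}$ and $N=q-|\ell|/2-i\ge0$, we obtain
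$$
\|\dd^iR_{q,\ell}\|\le\frac{C^q\,q!^2\,\delta_0^N}{\hat\ell!\,N!^2}\le C^q\delta_0^N\frac{|\ell|!}{\hat\ell!}\le C^q\delta_0^N\prod_k\jp{k}^{2|\ell_k|}.
$$
The last step is the multinomial formula, with $\sum\jp{k}^{-2}\le4$.

If $R_{q,\ell}\ne0$ then $|\ell|\le2q$ and $|E(\ell)|<\Lambda_q$, so $\nu(\ell)\le3q$. Since $b_k\le C\sqrt{\delta_0}\jp{k}^{-\tau}$ and $\rho_0\le\delta_0$, we get
$$
|R_{q,\ell}|_{Q_0,1}\,w_{Q_0,1}(\ell)\le(C\delta_0)^q\prod_k\jp{k}^{-(\tau-2)|\ell_k|}.
$$
As $p(\tau-2)>1$, summing the $p$-th powers gives $\|R_q\|_{Q_0,1}\le(C\delta_0)^q$. We set $h^{(0)}=Z_4+\sum_{q\ge3}R_{q,0}$, and $P^{(0)}$ collects the other terms. Then $\|P^{(0)}\|_{Q_0,1}\le C\delta_0^3$ and $\|\dd^i(h^{(0)}-Z_4)\|\le C\delta_0^{3-i}$.
\end{proof}

\section{Small divisors}

In this section and the next one, $(h,P)$ is adapted to a cell $Q$ of generation $n$, and $Q'$ is a child of $Q$, with corner $\zeta'$. Activity refers to generation $n$.

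\subsection{Preparatory lemmas}
The first lemma is a variant of the gain of one derivative in \cite{BP26}.

\begin{lemma}\label{lem:four}
Let $M\ge2$, and let $\ell\in\cL$ satisfy $\nu(\ell)\le M$. If at most three indices of $\ell$ have modulus larger than $M$, then all of them have modulus at most $M^6$.
\end{lemma}

\begin{proof}
Let $k_i$ be the large indices, with the signs of the $\ell_{k_i}$. Then
$$
\Big|\sum\pm k_i\Big|\le A:=M^2,\qquad\Big|\sum\pm k_i^2\Big|\le B:=M^5+M^3 .
$$
Indices with opposite signs are distinct. If all the signs agree, then $k_i^2\le B$. For two indices with opposite signs, $|k_1-k_2|\le A$ and $|k_1+k_2|\le B$. In the remaining case we may assume that the signs are $(+,+,-)$. Then $k_3=k_1+k_2+m$ with $|m|\le A$, and
$$
k_3^2-k_1^2-k_2^2=2(k_1+m)(k_2+m)-m^2 .
$$
The integers $k_1+m=k_3-k_2$ and $k_2+m=k_3-k_1$ are nonzero, so both have modulus at most $(B+A^2)/2$. In all cases, $|k_i|\le B+A^2+A\le M^6$.
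\end{proof}

\begin{definition}
A harmonic $\ell\ne0$ is \emph{critical} if $\nu(\ell)\le M_n$, all its indices lie in $[-M_n^6,M_n^6]$, and at most five of them are inactive.
\end{definition}

\begin{lemma}\label{lem:zoom}
If $\ell\in\cL\setminus\{0\}$ is not critical, then $w_{Q',3}(\ell)\le9\,\theta^{2.6}\,w_{Q,1}(\ell)$.
\end{lemma}

\begin{proof}
We bound the ratio in \eqref{mono}. If $\nu(\ell)>M$, it is at most $\exp(-4^{-n-1}M)\le\theta^3$.

If $k$ is inactive, then $(b_k')^2\le(\theta^{0.9}+7\theta)r_k\le\theta^{0.9}b_k^2$. So six inactive indices give a factor $\theta^{2.7}$.

In the remaining case, Lemma \ref{lem:four} provides four indices with $|k|>M$. We have $M^{-2(\sigma-\tau)}\le(\delta')^{0.3}$ and $M^{-2(s-\tau)}\le(\delta')^{1.3}$. Hence, for these indices,
$$
(b_k')^2\le15(\delta')^{1.3}\jp{k}^{-2\tau}\le3\theta^{1.3}b_k^2 .
$$
They give a factor $9\theta^{2.6}$.
\end{proof}

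\subsection{The probability of a small divisor}
For a finitely supported $\ell\in\Z^\Z$ we set $\Omega_\ell(I)=E(\ell)+\dd h(I)(\ell)$, so that $\{Z_2+h,u^\ell\}=\ic\Omega_\ell u^\ell$.

\begin{lemma}\label{lem:div}
Let $0<|\ell|\le M$. For every child $Q'$,
\begin{equation}\label{osc}
|\Omega_\ell-\Omega_\ell(\zeta')|_{Q',3}\le\gamma/2 .
\end{equation}
Assume moreover that $\ell$ is critical, or that all its indices are active. If $Q'$ is the child which contains $\xi$, then
$$
\PP\big(|\Omega_\ell(\zeta')|<\gamma \ \big| \ \xi\in Q\big)\le\theta^{0.02}.
$$
\end{lemma}

\begin{proof}
Since $\|\dd^2h\|\le C$, we have $\|\dd\Omega_\ell\|\le CM$. By Cauchy's estimate and \eqref{discs}, $\|\dd^2\Omega_\ell\|\le CM/\rho$ on $D_{1/2}(Q)$. By \eqref{nest}, the left side of \eqref{osc} is thus at most $CM\delta'\le\gamma/2$. It remains to bound the conditional probability that $|\Omega_\ell(\xi)|<2\gamma$.

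Suppose that $\ell$ is critical with no active index. Then $|\ell|\le5$, and $\ell\in\cL$ forces $|\ell|=4$ and $E(\ell)\ne0$. Since $\|\dd h\|$ is small, $|\Omega_\ell|\ge1/2$, and the probability is zero.

Otherwise, let $\ell^a\ne0$ be the restriction of $\ell$ to the active sites, and pick $j$ in its support. Set
$$
m=\Sigma(\ell),\qquad y=\ell^a-2me_j,\qquad W=\|\ell^a\|_{\ell^2}^2+m^2 .
$$
If $\ell$ is critical, then $m=0$ and $|\ell-\ell^a|\le5$. If all its indices are active, then $\ell=\ell^a$ and $\Sigma(y)=-m$. In both cases $\|\ell\|_*\|y\|_*\le36W$, $\|y\|_{\ell^1}\le2W$, and
$$
-\beta^{-1}\dd^2Z_4(\ell,y)=\|\ell^a\|_{\ell^2}^2+2m^2-2m\ell_j\ge W/3 .
$$
As $\dd^2(h-Z_4)$ is small, we deduce that $|\dd\Omega_\ell(y)|\ge|\beta|W/4$ on the convex set $Q$.

We now fix the inactive coordinates of $\xi$. Let $S$ be the set of active coordinates for which $\xi\in Q$ and $|\Omega_\ell(\xi)|<2\gamma$. With $l=16\gamma/(|\beta|W)$, the sets $S+Nly$, $N=0,1,2,\dots$, are pairwise disjoint. If $U$ is their union, the conditional probability of $S$ is that of $U$ minus that of $U+ly$. It is therefore at most the $L^1$ distance between the conditional density and its translate by $ly$. This density is a product. By Lemma \ref{lem:active}, each factor, extended by zero, has total variation at most $2\delta^{-1}\theta^{-0.92}$. So the probability is at most
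$$
2l\|y\|_{\ell^1}\delta^{-1}\theta^{-0.92}\le C\theta^{0.03}\le\theta^{0.02}.\qedhere
$$
\end{proof}

\section{The loop}

We enumerate, once and for all, the nonzero finitely supported elements of $\Z^\Z$. Among the first $n$ of them, let $\mathcal N_n$ be the set of those which satisfy $|\ell|\le M_n$ and have only active indices. This set only serves to obtain rational independence.

\begin{proposition}\label{prop:loop}
Let $(h,P)$ be adapted to a cell $Q$ of generation $n$. There is a family of children of $Q$, called \emph{good}, whose union has conditional probability at least $1-2\theta_n^{0.01}$. For each good child $Q'$, there exist a pair $(h',P')$ adapted to $Q'$ and a generator $\chi$ on $Q'$, with $\|\chi\|_{Q',3}\le\delta_n^{1.49}$, such that
\begin{itemize}
\item $(Z_2+h+P)\circ\Phi_\chi^1=Z_2+h'+P'$ on $\cU_1(Q')$,
\item $\|\dd(h'-h)\|\le\delta_n^{1.3}$ on $D_1(Q')$,
\item $|\Omega_\ell|\ge\gamma_n/2$ on $Q'$ for all $\ell\in\mathcal N_n$.
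\end{itemize}
\end{proposition}

The rest of this section is the proof.

\subsection{Step 1: A decomposition and a zoom}
Given a child $Q'$, we write $P=P^{\rm rem}+P^{\rm res}+P^{\rm nr}$. The series $P^{\rm rem}$ contains the harmonics which are not critical. The critical ones go to $P^{\rm res}$ if $|\Omega_\ell(\zeta')|<\gamma$, and to $P^{\rm nr}$ otherwise. The three series are real. By Lemma \ref{lem:zoom},
\begin{equation}\label{rem}
\|P^{\rm rem}\|_{Q',3}\le9\,\theta^{2.6}\delta^{5/2}.
\end{equation}

\subsection{Step 2: Selection of the good children}
The coefficients $P_\ell$ do not depend on $Q'$. Hence Lemma \ref{lem:div} gives
$$
\mathbb E\big(\|P^{\rm res}\|_{Q,1}^p \ \big| \ \xi\in Q\big)\le\theta^{0.02}\|P\|_{Q,1}^p\le\theta^{0.02}\delta^{5p/2}.
$$
We call $Q'$ good if $\|P^{\rm res}\|_{Q,1}^p\le\theta^{0.01}\delta^{5p/2}$, and if $|\Omega_\ell(\zeta')|\ge\gamma$ for all $\ell\in\mathcal N_n$. By Markov's inequality and Lemma \ref{lem:div}, this fails with conditional probability at most $\theta^{0.01}+n\theta^{0.02}\le2\theta^{0.01}$. For a good child, \eqref{osc} gives the last item of the proposition, and \eqref{mono} gives
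\begin{equation}\label{res}
\|P^{\rm res}\|_{Q',3}\le\theta^{3}\delta^{5/2}.
\end{equation}

\subsection{Step 3: The cohomological equation}
We set $\chi=\ic\sum_\ell\Omega_\ell^{-1}P^{\rm nr}_\ell u^\ell$, so that $\{Z_2+h,\chi\}=-P^{\rm nr}$. By Lemma \ref{lem:active}, $\chi$ is a generator on $Q'$. For its harmonics, \eqref{osc} and a Neumann series give $|\Omega_\ell^{-1}|_{Q',3}\le2/\gamma$. Hence
$$
\|\chi\|_{Q',3}\le2\gamma^{-1}\delta^{5/2}\le\delta^{1.49}.
$$

\subsection{Step 4: Conclusion of the proof}
By Lemma \ref{lem:flow}, we have on $\cU_1(Q')$
\begin{gather*}
(Z_2+h+P)\circ\Phi^1_\chi=Z_2+h+P^{\rm rem}+P^{\rm res}+L,\\
L=\sum_{j\ge1}\frac1{j!}\ad_\chi^j\Big(P-\frac{P^{\rm nr}}{j+1}\Big).
\end{gather*}
By \eqref{mono} and \eqref{lie}, $\|L\|_{Q',1}\le C\delta^{2.665}\le\delta^{2.66}$. Let $L_0$ be the coefficient of the harmonic $0$ in $L$. We set
$$
h'=h+L_0,\qquad P'=P^{\rm rem}+P^{\rm res}+L-L_0 .
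$$
Since $\rho'=\delta^{1.3231}$, we have $\|\dd L_0\|\le\delta^{1.3}$ and $\|\dd^2L_0\|\le2\delta^{0.0138}\le(\delta')^{0.01}$. By \eqref{rem} and \eqref{res},
$$
\|P'\|_{Q',1}\le C(\theta^{2.6}+\theta^3+\theta^{16})\delta^{5/2}\le(\delta')^{5/2}.
$$
So $(h',P')$ is adapted to $Q'$. \qed

\section{Convergence of the changes of variables}\label{sec:conv}

We start from Proposition \ref{prop:init} and apply Proposition \ref{prop:loop} repeatedly, to every good child. Let $\mathcal G$ be the Borel set of the $\xi$ whose cells $Q_1\supset Q_2\supset\cdots$ are all good. Then
\begin{equation}\label{proba}
\PP(\mathcal G)\ge1-2\sum_n\theta_n^{0.01}\ge1-C\varepsilon^{2c_0}.
\end{equation}
Fix $\xi\in\mathcal G$. We get pairs $(h^{(n)},P^{(n)})$ and, for $n\ge1$, generators $\chi_n$. They depend on $\xi$ only through $Q_n$. We set
$$
\Psi_{m,n}=\Phi^1_{\chi_{m+1}}\circ\dots\circ\Phi^1_{\chi_n}:\cU_1(Q_n)\to\cU_1(Q_m),\qquad\Psi_n=\Psi_0\circ\Psi_{0,n}.
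$$
Then $H\circ\Psi_n=Z_2+h^{(n)}+P^{(n)}$ and, by \eqref{flowest},
\begin{equation}\label{tail}
\|\Psi_{m,n}(u)-u\|_s\le3\delta_m^{0.16}\|u\|_s .
\end{equation}
Let $\bT_\xi^\C$ be the set of the points $v(\varphi)=(\sqrt{\xi_k}e^{\ic\varphi_k},\sqrt{\xi_k}e^{-\ic\varphi_k})_k$ with $\varphi\in\ell^\infty$ and $\|\Im\varphi\|_{\ell^\infty}<1$. It is contained in every $\cU_1(Q_n)$.

\subsection{The limit map}

\begin{lemma}\label{lem:conv}
On $\bT_\xi^\C$, the maps $\Psi_n$ converge for $\|\cdot\|_s$, uniformly in $v$ and in $\xi\in\mathcal G$. The limit $\Psi$ satisfies \eqref{close} on $\bT_\xi^\C$, and it is continuous and injective on $\bT_\xi$.
\end{lemma}

\begin{proof}
Let $v\in\bT_\xi^\C$. The function $t\mapsto\Psi_{m,n}(\Phi^t_{\chi_{n+1}}(v))$ is holomorphic for $|t|<\delta_n^{-0.15}$. By \eqref{flowest} and \eqref{tail}, it is bounded by $C\varepsilon$ in $X_s^\C$. Schwarz' lemma, applied to each coordinate, gives
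$$
\|\Psi_{m,n+1}(v)-\Psi_{m,n}(v)\|_s\le C\varepsilon\delta_n^{0.15}.
$$
So $\Psi_{m,n}$ converges uniformly to a map $\Psi_{m,\infty}$ which satisfies \eqref{tail}. The map $\Psi=\Psi_0\circ\Psi_{0,\infty}$ is continuous on $\bT_\xi$, and $\|\Psi(v)-v\|_s\le C\varepsilon^{1.32}\le\varepsilon^{5/4}$.

The values of $\Psi_{m,\infty}$ lie in the closure of $\cU_2(Q_{m+1})$, hence in $\cU_1(Q_m)$. So $\Psi=\Psi_m\circ\Psi_{m,\infty}$, where $\Psi_m$ is injective. If $\Psi(v)=\Psi(\tilde v)$, then $\Psi_{m,\infty}(v)=\Psi_{m,\infty}(\tilde v)$ for all $m$. Letting $m\to\infty$ in \eqref{tail}, we get $v=\tilde v$.
\end{proof}

\subsection{The remainder}

\begin{lemma}\label{lem:error}
For all $v\in\bT_\xi$, we have $\|\dd\Psi_n(v)V_{P^{(n)}}(v)\|_\tau\le C\delta_n^{0.1}$.
\end{lemma}

\begin{proof}
We use \eqref{field} and \eqref{second} with $B=1$. Since $b_i\ge\delta^{0.65}\jp{i}^{-\tau}$ for all $i$,
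$$
\frac{|v_j|}{b_jb_k}\le\delta^{-1.3}\jp{j}^{\tau-s}\jp{k}^\tau\le\delta^{-1.3}|\ell|^s\jp{k}^{2\tau-s}.
$$
The weight $e^{|\ell|}$ absorbs $|\ell|^{s+1}$, and $s-2\tau\ge\sigma$. So $V=V_{P^{(n)}}(v)$ satisfies $\|V\|_\sigma\le C\delta^{5/2}/\rho=C\delta^{1.19}$. For complex $|t|\le\delta^{-0.1}$, it follows that
$$
|I_k(v+tV)-\xi_k|\le C\delta^{1.09}\jp{k}^{-2\sigma}\le r_k/2,\qquad|(v+tV)_k|\le2b_k .
$$
Thus $v+tV\in\cU_1(Q_n)$. On this set $\Psi_n$ is bounded by $C$ in $X_\tau^\C$, and we conclude by Cauchy's estimate in $t$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm:main}}
The argument applies to all the laws of Subsection \ref{sub:const}. By \eqref{proba} we may assume that $\xi\in\mathcal G$. Since $\bT_\xi$ is compact, Lemma \ref{lem:conv} provides the homeomorphism $\Psi$ and \eqref{close}.

Set $\omega_k^{(n)}=k^2+\partial_kh^{(n)}(\xi)$. By Proposition \ref{prop:loop}, $|\omega_k^{(n+1)}-\omega_k^{(n)}|\le2\delta_n^{1.3}$. So $\omega^{(n)}$ has a limit $\omega$. By Proposition \ref{prop:init},
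$$
|\omega_k-k^2-\partial_kZ_4(\xi)|\le C\delta_0^{1.3}\le\varepsilon^{5/2}.
$$
Let $\ell\ne0$ be an integer vector with finite support in $\operatorname{supp}\xi$. Since $r_{n,k}\to0$, it belongs to $\mathcal N_n$ for $n$ large. Then $|\ell\cdot\omega|\ge\gamma_n/2-CM_n\delta_n^{1.3}>0$.

It remains to prove the invariance. Since $\dd\Psi_n$ is symplectic and invertible on $X_\tau^\C$, we have
$$
V_H\circ\Psi_n=\dd\Psi_n\,V_{Z_2+h^{(n)}+P^{(n)}}\qquad\text{on }\bT_\xi .
$$
Given $v\in\bT_\xi$, the curve $v^{(n)}(t)=(e^{-\ic\omega_k^{(n)}t}v_k)_k$ is $C^1$ in $X_\tau$, and it is a trajectory of $Z_2+h^{(n)}$. By Lemma \ref{lem:error}, $u^{(n)}=\Psi_n(v^{(n)})$ satisfies
$$
\|\dot u^{(n)}-V_H(u^{(n)})\|_\tau\le C\delta_n^{0.1}.
$$
By Lemma \ref{lem:conv}, $u^{(n)}(t)$ converges in $X_\tau$ to $\Psi((e^{-\ic\omega_kt}v_k)_k)$, locally uniformly in $t$. Near the origin, $V_H$ is continuous from $X_\tau$ to $X_{\tau-2}$. Passing to the limit in the integrated equation shows that the limit solves \eqref{NLS}. \qed

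\subsection{Proof of Corollary \ref{cor:max}}
Here $\sqrt{\xi_k}\ge\varepsilon\jp{k}^{-s}/\sqrt2$, so \eqref{close} implies \eqref{maximal}. The maps $\varphi\mapsto\Psi_n(v(\varphi))$ are bounded in $X_s^\C$ and have holomorphic coordinates. They are therefore holomorphic from the strip $\|\Im\varphi\|_{\ell^\infty}<1$ to the Banach space $X_s^\C$. So is their uniform limit, and the differentials converge.

Near $\bT_\xi$, the formula $u_k=\sqrt{\xi_k}e^{x_k+\ic\vartheta_k}$ defines analytic local coordinates $(x,\vartheta)\in\ell^\infty\times\ell^\infty$ on $X_s$. In these coordinates $\Psi(v(\varphi))$ reads $(x(\varphi),\varphi+g(\varphi))$. By \eqref{close} on the strip and Cauchy's estimate, the periodic maps $x$ and $g$ are $O(\varepsilon^{1/4})$ in $C^1$ for real $\varphi$. Hence $\mathrm{Id}+g$ is an analytic diffeomorphism, and $\mathcal T$ is an analytic graph over the angles.

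Let $T$ be a tangent space of $\mathcal T$. It is isotropic, because $\bT_\xi$ is isotropic and the $\Psi_n$ are symplectic. We have $X_s=T\oplus N$, where $N=\{\dd\vartheta=0\}$ is also isotropic. If a vector is orthogonal to $T$, its component in $N$ is orthogonal to both $T$ and $N$, so it vanishes. Thus $T$ is Lagrangian. \qed

\subsection{Proof of Theorem \ref{thm:gauss}}
Let $\mu$ be the law of the initial datum. We set
$$
s=\varsigma-\eta,\qquad\varepsilon=\kappa|\log\kappa|/2,\qquad a_k=\varepsilon^2\jp{k}^{-2s},\qquad\lambda_k=\tfrac14\jp{k}^{2\eta}\log^2\kappa .
$$
Under $\mu$, the actions are independent exponential variables. The probability that $I_k>a_k$ for some $k$ is at most $\sum e^{-\lambda_k}\le\kappa$. Conditionally on the complement, their law is that of Subsection \ref{sub:const}, with $J_k^0=[0,a_k]$. So $\{v \,|\, I(v)\in\mathcal G\}$ has measure at least $1-C\varepsilon^{2c_0}$. We have to show that the union of the deformed tori is large too.

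We follow the truncation method for the transport of Gaussian measures \cite{Tzv15}. By outer regularity, if $A$ is compact and $F_N$ are continuous maps converging uniformly on $A$ to $F_\infty$, then
\begin{equation}\label{usc}
\mu(F_\infty(A))\ge\limsup_N\mu(F_N(A)).
\end{equation}

\begin{lemma}\label{lem:qi}
Let $2\le s'<s$. Let $\chi$ be a real Hamiltonian with a holomorphic vector field on an open subset of $X_{s'}^\C$. Let $G$ be a function on this open set, continuous for $\|\cdot\|_{s'}$, which equals $\kappa^{-2}\sum_k\jp{k}^{2\varsigma}\{I_k,\chi\}$ at finitely supported points. Let $A$ be a compact set of real points whose trajectories exist for $0\le t\le1$, stay in a bounded subset of $X_s$, and satisfy $|G|\le\lambda$. Then $\mu(\Phi_\chi^1(A))\ge e^{-\lambda}\mu(A)$.
\end{lemma}

\begin{proof}
Let $\Pi_N$ be the projection on the modes $|k|\le N$. Let $F_N^t$ act on these modes as the flow of $\chi\circ\Pi_N$, and on the other ones as the identity. The union of the trajectories is compact in $X_{s'}$. On it $\Pi_N\to\mathrm{Id}$ uniformly, and near it $V_\chi$ is Lipschitz. So $\Pi_N\Phi_\chi^t(u)$ solves the truncated system up to $o(1)$. By Gr\"onwall's lemma, $F_N^t$ and $\Pi_NF_N^t$ converge to $\Phi^t_\chi$ in $X_{s'}$, uniformly on $[0,1]\times A$.

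The truncated flow preserves Lebesgue measure, and it changes $\kappa^{-2}\sum_{|k|\le N}\jp{k}^{2\varsigma}I_k$ by at most $\lambda+o(1)$. Hence $\mu(F_N^1(A))\ge e^{-\lambda-o(1)}\mu(A)$, and we conclude by \eqref{usc}.
\end{proof}

\noindent\emph{$\bullet$ Step 1: separating the cells.} We remove from $\mathcal G$ the $\xi$ with a vanishing coordinate. We also remove $\xi$ if, at some generation $n\ge1$ and for some cut site $k$, $\xi_k$ is within $\delta_n^{1.2}$ of an endpoint of $J_k$. By Lemma \ref{lem:active}, this costs a probability at most $\sum\delta_n^{0.1}$. By inner regularity, what remains contains a compact set $\mathcal G'$ such that the compact set $\mathcal K=\{v \,|\, I(v)\in\mathcal G'\}$ has measure at least $1-C\varepsilon^{2c_0}$.

For $v\in\mathcal K$, we define $\Psi_{m,n}(v)$ and $\Psi(v)$ by taking $\xi=I(v)$. The cells of generation $n$ split $\mathcal K$ into finitely many disjoint compact pieces, so $\Psi_{0,n}$ is continuous on $\mathcal K$.

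The images of these pieces are disjoint. Indeed, let $j\le n$ be the first generation at which the cells of $v$ and $\tilde v$ differ. For some $k$, $|I_k(v)-I_k(\tilde v)|\ge2\delta_j^{1.2}$. By \eqref{flowest}, $\Psi_{j-1,n}$ moves each action by at most $2\delta_j^{1.4}$. So $\Psi_{j-1,n}(v)\ne\Psi_{j-1,n}(\tilde v)$, and we then apply to both points the same injective map $\Psi_{0,j-1}$.

\smallskip
\noindent\emph{$\bullet$ Step 2: the flows of the loop.} For $\chi_{n+1}$, the function $G$ is a finite sum over $|k|\le M_n^6$. By Lemma \ref{lem:flow}, along trajectories of size $C\varepsilon$ in $X_s$,
$$
|G|\le C\kappa^{-2}\varepsilon^2\delta_n^{0.165}\sum_{|k|\le M_n^6}\jp{k}^{2\eta}\le\delta_n^{0.1}.
$$
We apply Lemma \ref{lem:qi} with $s'=\tau$, on each piece and to each flow. By Step 1, $\mu(\Psi_{0,n}(\mathcal K))\ge e^{-2\delta_0^{0.1}}\mu(\mathcal K)$. By \eqref{usc}, the same bound holds for $\Psi_{0,\infty}(\mathcal K)$.

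\smallskip
\noindent\emph{$\bullet$ Step 3: the first normal form.} We use a symbol bound familiar from modified energy estimates (see e.g. \cite{Kne24}). Let $N_1\ge N_2\ge N_3$ be the three largest of the $\jp{k_i}$. Then $N_1\le2qN_2$ and
$$
\Big|\sum_{i\le q}\jp{k_i}^{2\varsigma}-\sum_{i>q}\jp{k_i}^{2\varsigma}\Big|\le CqN_1^{2\varsigma-2}\big(|E(\bk)|+N_3^2\big).
$$
Indeed, if the two largest terms have opposite signs, then $N_1^2-N_2^2\le|E(\bk)|+2qN_3^2$ and we use the mean value theorem. Otherwise $N_1^2\le|E(\bk)|+2qN_3^2$.

By Proposition \ref{prop:nf}, the function $G$ associated with $S_q$ thus has a symbol bounded by $\kappa^{-2}C^q(N_1N_2)^{\varsigma-1}N_3^2$. We take $s'=\varsigma-\frac13$, so that $X_{s'}\subset H^{\varsigma-1}$. By Young's inequality, $G$ is a continuous polynomial on $X_{s'}^\C$, with $|G(u)|\le\kappa^{-2}C^q\|u\|_{s'}^{2q}$. For $\|u\|_s\le C\varepsilon$, the sum of these bounds over $q\ge2$ is at most $\kappa$. Lemma \ref{lem:qi} and \eqref{usc} now give
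$$
\mu(\Psi(\mathcal K))\ge e^{-\kappa}\mu(\Psi_{0,\infty}(\mathcal K))\ge1-C\varepsilon^{2c_0}\ge1-\kappa^{c_0}.
$$

\smallskip
\noindent\emph{$\bullet$ Step 4: conclusion.} Let $u(0)=\Psi(v)$ with $v\in\mathcal K$. By the proof of Theorem \ref{thm:main} and uniqueness in $H^1$, the solution is $u(t)=\Psi((e^{-\ic\omega_kt}v_k)_k)$. It is almost periodic in $H^r$ for $r<s-\frac12$, and by rational independence it is dense in $\Psi(\bT_{I(v)})$. Finally, \eqref{close} gives
$$
\big||u_k(t)|-|u_k(0)|\big|\le2\varepsilon^{5/4}\jp{k}^{-s}\le\kappa^{6/5}\jp{k}^{-\varsigma+\eta},
$$
which completes the proof. \qed

\end{document}
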